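\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\Ha{{\mathcal H}}
\def\Ea{{\mathcal E}}
\def\Ua{{\mathcal U}}
\def\Ia{{\mathcal I}}
\def\La{{\mathcal L}}
\def\F{{\mathsf F}}
\def\la{\langle}
\def\ra{\rangle}
\def\Sym{\operatorname{Sym}}
\def\Hess{\operatorname{Hess}}

\begin{document}

\title[Gradient flow with a planted direction]
{The gradient flow threshold\\ of the spiked matrix-tensor model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider gradient flow, started at a uniformly random point, for the likelihood of the spiked matrix-tensor model, and more generally for a spherical mixed spin glass with a planted direction. We prove that the flow becomes correlated with this direction in time $O(\log N)$ exactly above the threshold predicted by Sarao Mannelli, Biroli, Cammarota, Krzakala and Zdeborov\'a, and we compute the time it takes to first order.

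We then identify the limiting overlap in the matrix-tensor model. The proofs carry the mean-field equations for the magnetization and for the overlap of two replicas from bounded to logarithmic times.
\end{abstract}

\maketitle

\section{Introduction}

Gradient methods often recover a hidden signal even though the function they optimize has many spurious local optima. One would like to know exactly when this happens. The standard test case in statistical physics is the {\em spiked matrix-tensor model} of \cite{SM3,SM1}.

The model is defined as follows. For $q\ge2$, let $J_q$ be the symmetrization of a $q$-tensor on $\R^N$ with independent ${\mathcal N}(0,1/N)$ entries, independently for different $q$. Fix $p\ge3$ and noise levels $\Delta_2,\Delta_p>0$. An unknown unit vector $v$ is observed through
$$v^{\otimes2}+\sqrt{2\Delta_2}\,J_2\qquad\mbox{and}\qquad v^{\otimes p}+\sqrt{p\Delta_p}\,J_p\,.$$
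Up to an additive constant, the log-likelihood of a unit vector $x$ is $N\Ha(x)$, where
\begin{equation}\label{eq:H}
\Ha(x)=H(x)+f(\la x,v\ra),\qquad H(x)=\sum_{q=2}^d a_q\la J_q,x^{\otimes q}\ra .
\end{equation}
Here $H$ is a spherical spin glass, with $\E H(x)H(y)=N^{-1}\nu(\la x,y\ra)$ for $\nu(r)=\sum_q a_q^2r^q$, and
\begin{equation}\label{eq:mt}
f(r)=\nu(r)=\frac{r^2}{2\Delta_2}+\frac{r^p}{p\Delta_p}\,.
\end{equation}
We study the gradient flow on the unit sphere,
\begin{equation}\label{eq:flow}
\dot x_t=\nabla\Ha(x_t)-\mu_tx_t,\qquad \mu_t=\la x_t,\nabla\Ha(x_t)\ra,
\end{equation}
with $x_0$ uniform and independent of the disorder. The quantity of interest is the {\em magnetization} $M_t=\la x_t,v\ra$, which starts at order $N^{-1/2}$.

Following the numerical study \cite{SM1}, the authors of \cite{SM2} predicted that the flow finds the signal precisely when
\begin{equation}\label{eq:GF}
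\Delta_2<\Delta_2^{\rm GF}:=\frac{-\Delta_p+\sqrt{\Delta_p^2+4(p-1)\Delta_p}}{2(p-1)}\,.
\end{equation}
Their argument is that the flow first approaches marginally stable critical points, and that these become unstable towards $v$ through a transition of the type found in \cite{BBP}. According to their Kac--Rice computation, part of the region \eqref{eq:GF} still contains exponentially many spurious local maxima, which the flow has to avoid.

To our knowledge this prediction has remained open. Ben Arous, Gheissari and Jagannath \cite{BGJ} treat landscapes of the form \eqref{eq:H} and locate thresholds on the scale of powers of $N$, which does not resolve \eqref{eq:GF}. Sharp results are available for the matrix model alone, where the disorder can be diagonalized \cite{LSS,GGY}. With a tensor present, the mean-field equations of \cite{CK} have been justified on bounded time intervals \cite{BDG,DGM,Z,DS}. The same restriction applies to the upper bound on the energy in \cite{S}, and to the theorem of Huang and Sellke \cite{HS} that Langevin dynamics does not find stable local optima. Recovery from a random start, however, needs a time of order $\log N$. Moreover, the long-time behavior of these equations for mixed models is still being worked out in physics \cite{FFR,LCLR}.

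Here we prove the prediction on the time scale $\log N$. Our starting point is Zamfir's treatment \cite{Z} of a spin glass in a magnetic field. He adds two quantities to the correlation and the response: the magnetization, and the overlap of two replicas sharing the disorder. Both are driven by the response of a single replica. In \eqref{eq:flow} the signal acts as a magnetic field of intensity $f'(M_t)$, so the first of these equations governs the growth of $M_t$. We solve the second at finite $N$, as an equation for an operator, and deduce that the flow cannot come to rest in a strictly stable spurious state. This in turn keeps the errors in the mean-field equations small up to logarithmic times. No description of the aging regime is needed.

Three further ideas are borrowed. Varying the correlation of replicas continuously, in order to exclude stable optima, comes from \cite{HS2,HS}. Successive Gaussian conditioning is due to Bolthausen \cite{Bo}; see \cite{LFW} for its use with a growing number of steps. The representation of the response by a semicircular process is that of Guionnet and Mazza \cite{GM}.

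\section{Main Results}

We first allow any $\nu$ with $a_2\neq0$, and any polynomial $f$ with $f'(0)=0$ and $f''(0)>0$. Set
$$\sigma=\sqrt{\nu''(1)},\qquad \vartheta(m)=\frac{f'(m)}m,\qquad \theta=\vartheta(0)=f''(0),\qquad \lambda=\frac{(\theta-\sigma)_+^2}{\theta}\,,$$
and $\tau_\epsilon=\inf\{t:|M_t|\ge\epsilon\}$. An event holds {\em with high probability} if its probability tends to one as $N\to\infty$.

\begin{theo}\label{thm-threshold}
{\rm (a)} If $\theta\le\sigma$, then for all $A,\eta>0$, with high probability
$$\sup_{t\le A\log N}|M_t|\le N^{-1/2+\eta}.$$
{\rm (b)} If $\theta>\sigma$, there is $\epsilon_0>0$ such that for every $\epsilon\in(0,\epsilon_0]$,
$$\frac{\tau_\epsilon}{\log N}\longrightarrow\frac1{2\lambda}\qquad\mbox{in probability.}$$
\end{theo}

In the model \eqref{eq:mt} we have $\theta=1/\Delta_2$ and $\sigma^2=1/\Delta_2+(p-1)/\Delta_p$, so $\theta>\sigma$ is exactly \eqref{eq:GF}. If the tensor is discarded, the condition becomes $\Delta_2<1$. Thus, for $\Delta_2^{\rm GF}\le\Delta_2<1$, gradient flow succeeds in logarithmic time on the matrix alone and fails to do so on the full likelihood.

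Above the threshold, we also determine where the flow ends.

\begin{theo}\label{thm-limit}
Assume \eqref{eq:mt} and \eqref{eq:GF}. Then the equation
\begin{equation}\label{eq:mstar}
(1-m^2)\,\vartheta(m)^2=\nu'(1)
\end{equation}
has a unique root $m_*$ in $(0,1)$. Fix $\eta>0$. If $p$ is even, then with high probability $x_t$ converges as $t\to\infty$ to a non-degenerate local maximum of $\Ha$, and
$$\big|\,|M_t|-m_*\big|\le\eta\qquad\mbox{for all }\ t\ge(1+\eta)\frac{\log N}{2\lambda}\,.$$
If $p$ is odd, the same holds with $M_t$ in place of $|M_t|$, on an event whose probability tends to $1/2$.
\end{theo}

For odd $p$ the flow leaves the equator towards $-v$ in the remaining half of the cases, and we do not identify its limit there. We make no claim below the threshold for times much larger than $\log N$, nor about positive temperature.

Section \ref{sec-mf} puts the gradient in mean-field form. Section \ref{sec-rep} bounds $\mu_t$ by means of two replicas, and Section \ref{sec-mag} solves the equation for the magnetization. Both theorems are proved in Section \ref{sec-rec}.

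Throughout, $\ell=\log N$ and $T=A\ell$ for a fixed $A$. The positive constants $K,c$ depend only on $\nu,f,A$ and may change from line to line. We write $\theta_t=\vartheta(M_t)$ and
\begin{equation}\label{eq:Lambda}
\Lambda(\beta)=\max_{0\le r\le1}\big\{2\sigma\sqrt{1-r}+\beta r\big\}
=\begin{cases}2\sigma,&\beta\le\sigma,\\ \beta+\sigma^2/\beta,&\beta>\sigma.\end{cases}
\end{equation}
This function is Lipschitz in $(\beta,\sigma)$, and $\Lambda(\theta)-2\sigma=\lambda$.

\section{Mean-Field Form of the Dynamics}\label{sec-mf}

In this section we show that the flow stays close to a subspace of small dimension, on which $\nabla H$ is the sum of a cavity field and a reaction term.

\subsection{Exploring the Disorder}

For a Euclidean space $U$ and a linear map $L$, let
$$\F(U)=\bigoplus_{q=2}^d\Sym^{q-1}(U),\qquad \F(L)=\bigoplus_{q=2}^dL^{\otimes(q-1)},\qquad
\phi(x)=\bigoplus_{q=2}^d\sqrt q\,a_q\,x^{\otimes(q-1)}.$$
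The derivative of $\phi$ at $x\in U$ is a linear map $\phi'(x):U\to\F(U)$. For $|x|=1$ and $y\in U$,
\begin{equation}\label{eq:phi}
\begin{gathered}
\la\phi(x),\phi(y)\ra=\nu'(\la x,y\ra),\qquad \phi'(x)^*\phi(y)=\nu''(\la x,y\ra)\,y,\\
|\phi'(x)y|^2=\sigma^2|y|^2+\nu'''(1)\la x,y\ra^2 .
\end{gathered}
\end{equation}

An {\em exploration} of length $n$ is an orthonormal sequence $e_1,\dots,e_n$, with spans $U_k={\rm span}(e_1,\dots,e_k)$, of the following kind. We have $e_1=v$, and $e_2$ is independent of the disorder. For $k\ge2$, the vector $e_{k+1}$ is a measurable function of $e_1,\dots,e_k$, of the restriction of $\nabla H$ to $U_k$, and of randomness independent of the disorder. We write $U=U_n$, and $P_k$ for the orthogonal projection onto $U_k$.

\begin{prop}\label{prop-V}
There is $K$ such that, for any exploration with $\delta:=(n\ell)^KN^{-1/2}\to0$, with high probability there exists a linear isometry $V:\F(U)\to\R^N$ satisfying
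\begin{equation}\label{eq:causal}
V^*U_2=\{0\},\qquad V^*U_k\subset\F(U_{k-1})\quad(3\le k\le n),
\end{equation}
and
\begin{equation}\label{eq:grad}
\nabla H(x)=V\phi(x)+\phi'(x)^*V^*x+{\mathsf e}(x),\qquad|{\mathsf e}(x)|\le\delta\quad(x\in U,\ |x|\le2).
\end{equation}
\end{prop}

Since ${\mathsf e}$ is a polynomial of bounded degree, its derivative is then at most $K\delta$ on the unit ball of $U$.

\begin{proof}[Proof of Proposition \ref{prop-V}]
Complete $e_1,\dots,e_n$ to an orthonormal basis of $\R^N$. Let $E_\alpha$ be the associated orthonormal bases of symmetric tensors, indexed by multisets $\alpha$. Define the {\em level} of $\alpha$ as $k(\alpha)=\max(2,\max\alpha)$. Call $\alpha$ {\em degenerate} if $k(\alpha)=2$, or if its largest element is repeated and is at most $n$.

For $k\ge2$ let $\La_k=\Sym(U_k^{\otimes(q-1)}\otimes\R^N)$, and put $\La_1=\{0\}$. The restriction of $\nabla H$ to $U_{k-1}$ is determined by the projections of the tensors $J_q$ on the spaces $\La_{k-1}$. Given these projections and the auxiliary randomness, $U_k$ is therefore known. By induction, the projections of the $\sqrt N J_q$ on $\La_k\ominus\La_{k-1}$ are conditionally independent standard Gaussian vectors.

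The space $\La_k\ominus\La_{k-1}$ is spanned by two orthogonal families. One consists of the degenerate $E_\alpha$ of size $q$ and level $k$. The other consists of the tensors $\Sym(E_\alpha\otimes y)$, with $\alpha$ of size $q-1$ and level $k$, and $y\perp U_k$. The latter have norm $|y|/\sqrt q$. Hence the vectors
$$g_\alpha=\sqrt q\,(I-P_k)\,J_q(E_\alpha,\cdot),\qquad|\alpha|=q-1,\quad k(\alpha)=k,$$
are conditionally independent with law ${\mathcal N}(0,(I-P_k)/N)$. Gaussian tail bounds and a union bound give, with high probability,
$$|\la g_\alpha,g_{\alpha'}\ra-{\bf 1}_{\alpha=\alpha'}|\le\ell^2N^{-1/2}\quad\mbox{for all }\alpha,\alpha',$$
and $|\la J_q,E_\alpha\ra|\le\ell^2N^{-1/2}$ for all degenerate $\alpha$ of size $q$.

Define $V_0$ on $\F(U)$ by $V_0E_\alpha=g_\alpha$. For $z=\sum_jz_je_j$,
$$H_0(z):=\la z,V_0\phi(P_nz)\ra=\sum_{j\ge3}z_j\sum_q q\,a_q\,J_q\big((P_{(j-1)\wedge n}z)^{\otimes(q-1)},e_j\big).$$
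So $H-H_0$ consists of the degenerate monomials of $H$, and of its monomials of degree at least two in $(z_j)_{j>n}$. The latter have zero gradient on $U$. This proves \eqref{eq:grad} for $V_0$. Also $g_\alpha\perp U_{k(\alpha)}$, which is \eqref{eq:causal}.

Finally, apply the Gram--Schmidt procedure to the $g_\alpha$ in order of decreasing level. This preserves the relations $g_\alpha\perp U_{k(\alpha)}$ and changes $V_0$ by at most $(n\ell)^KN^{-1/2}$ in norm. Enlarging $K$ completes the proof.
\end{proof}

\subsection{Following the Flow}

Write $x_0=M_0v+(1-M_0^2)^{1/2}e_2$. Then $M_0$ and $e_2$ are independent, and $\sqrt N M_0$ is asymptotically standard normal. By the usual net argument, the injective norms of the $J_q$ are at most $K$ with high probability, and we work on this event. All derivatives of $\Ha$ are then bounded on bounded sets, uniformly in $N$. Since $\frac d{dt}\Ha(x_t)=|\dot x_t|^2$,
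\begin{equation}\label{eq:energy}
|\mu_t|+|\dot x_t|\le K,\qquad \int_0^T|\dot x_t|^2dt\le K .
\end{equation}
We denote by $\Hess\Ha$ the Riemannian Hessian on the sphere.

\begin{lem}\label{lem-explore}
Consider one or two solutions of \eqref{eq:flow}, started in $U_2$ independently of the disorder. There is an exploration of length at most $\ell^5$ such that, with high probability, for each solution and all $t\le T$:

{\rm (i)} $x_t$ and $\dot x_t$ are within distance $e^{-c\ell^2}$ of $U$;

{\rm (ii)} there are orthonormal $\bar x,y\in U$ such that $|\bar x-x_t|\le K/\ell$, and $\Hess\Ha(\bar x)[y,y]$ is within $K/\ell$ of the largest eigenvalue of $\Hess\Ha(\bar x)$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem-explore}]
The vector field in \eqref{eq:flow} is a polynomial. Its complexification is bounded by $K$ and is $K$-Lipschitz on the ball of radius $3$. So there is a constant $s_0>0$ such that the solution from any point of norm at most $2$ is analytic and bounded by $3$ for $|t|\le2s_0$. Its Taylor polynomial of degree $\lceil\ell^2\rceil$ approximates it within $e^{-c\ell^2}$ in $C^1[0,s_0]$.

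Each Taylor coefficient is determined by the restriction of $\nabla H$ to the span of $v$ and the earlier coefficients. We adjoin the coefficients one at a time, choosing an arbitrary new direction if one of them is already in the span, and restart from the endpoint of the polynomial. After $T/s_0$ restarts the error is at most $e^{KT}e^{-c\ell^2}$. This gives (i) with $O(\ell^3)$ vectors.

For each time in $\ell^{-1}{\mathbb Z}\cap[0,T]$, let $\bar x$ be the normalized approximation. Let $W=\Hess\Ha(\bar x)+KI$, acting on $\bar x^\perp$, with $K$ so large that $W\ge I$. Take an independent uniform unit vector $y_0\perp\bar x$, and adjoin $W^jy_0$ for $0\le j\le\lceil\ell^2\rceil$. This is allowed because $\nabla^2H(\bar x)y$ is determined by $\nabla H$ on ${\rm span}(\bar x,y)$. Except with probability $O(N^{-1/2})$, the vector $y_0$ has a component of size at least $1/N$ along a top eigenvector of $W$. The last iterate, normalized, is then the required $y$. This uses $O(\ell^4)$ vectors in all.
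\end{proof}

From now on $\delta=\ell^KN^{-1/2}$, and we assume $|M_0|\le\ell N^{-1/2}$, as we may. On $[0,T]$ we replace $x_t$ by $P_nx_t/|P_nx_t|$ without changing notation. This alters $x_t$ and $\dot x_t$ by $O(e^{-c\ell^2})$, and preserves $x_0$ and \eqref{eq:energy}. The new path lies on the unit sphere of $U$ and satisfies
\begin{equation}\label{eq:mf}
\dot x_t=V\phi(x_t)+\phi'(x_t)^*V^*x_t+\theta_tM_tv-\mu_tx_t+\varepsilon_t,
\end{equation}
where $\varepsilon_t={\mathsf e}(x_t)+O(e^{-c\ell^2})$, so $|\varepsilon_t|\le2\delta$. The next two sections are deterministic.

\section{The Overlap of Two Replicas}\label{sec-rep}

The key estimate of the paper bounds the radial derivative at every point of $U$ where the spherical gradient is small.

\begin{prop}\label{prop-rep}
Let $V$ be an isometry satisfying \eqref{eq:causal}. For every unit vector $x\in U$ and $a\in(0,1]$ there is $\kappa\in[0,1]$ with the following property. For all $\mu,h\in\R$ and $\beta>0$, setting $m=\la x,v\ra$ and $g=V\phi(x)+\phi'(x)^*V^*x+hv-\mu x$, we have
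$$\mu\le\beta+\frac{\sigma^2}\beta+\kappa(h-\beta m)m-\frac{\beta\kappa}2\Big|x-mv-\frac{V\phi(x)}\beta\Big|^2+\frac{\nu'''(1)a^2}{2\beta}+\frac{|g|}a\,.$$
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop-rep}]
For $\rho\in[0,1]$, consider the equation
\begin{equation}\label{eq:B}
B=\rho\,(I-VV^*)+V\,\F(B_U)\,V^*
\end{equation}
for a symmetric operator $B$ on $\R^N$, where $B_U$ is its compression to $U$. One should think of $Q(t,u)=\la x_t,Bx_u\ra$ as the overlap of two replicas which share the disorder, and whose remaining inputs have correlation $\rho$. Indeed, inserting \eqref{eq:rep} below into \eqref{eq:B} produces the term $\iint R\,\nu'(Q)\,R$ of the integrated overlap equation of \cite[Proposition 2.2]{Z}.

By \eqref{eq:causal}, equation \eqref{eq:B} determines the compression of $B$ to $U_2$, then successively its compressions to $U_3,\dots,U_n$, and then $B$ itself. So the solution is unique, and is reached after finitely many iterations starting from $0$. It is therefore a polynomial in $\rho$, and $0\le B\le\rho I$, since the iteration preserves these inequalities. By uniqueness, $B=I$ when $\rho=1$. We can thus choose $\rho$ so that
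$$\la x,(I-B)x\ra=a^2,$$
and then $\kappa:=(1-\rho)/a^2\in[0,1]$.

Write $\phi=\phi(x)$, $w=V^*x$ and $D=I-\F(B_U)\ge(1-\rho)I$, and set $|w|_D^2=\la w,Dw\ra$. We have $I-B=(1-\rho)(I-VV^*)+VDV^*$ and $V^*v=0$. Hence
\begin{equation}\label{eq:a}
a^2=|w|_D^2+(1-\rho)\big(m^2+|x-mv-Vw|^2\big).
\end{equation}
Take the inner product of $g$ with $(I-B)x$, a vector of norm at most $a$. This gives
\begin{equation}\label{eq:test}
\mu a^2\le\la w,D\phi\ra+\la\phi'(x)(I-B_U)x,w\ra+(1-\rho)hm+a|g| .
\end{equation}
Since $|\phi|_D^2=\nu'(1)-\nu'(1-a^2)\le\sigma^2a^2$, completing the square yields
\begin{equation}\label{eq:first}
\la w,D\phi\ra\le\frac\beta2|w|_D^2+\frac{\sigma^2a^2}{2\beta}-\frac\beta2(1-\rho)\Big|w-\frac\phi\beta\Big|^2 .
\end{equation}

For the second term, let $\iota:U\to U\oplus U$ be the isometry $\iota y=(B_U^{1/2}y,(I-B_U)^{1/2}y)$, and let $\Pi$ be the projection on the first summand. The vector $b=(I-\Pi)\iota x$ satisfies $\iota^*b=(I-B_U)x$ and $|b|^2=\la b,\iota x\ra=a^2$. As $\Pi b=0$, the orthogonal projection $\F(\Pi)$ annihilates $\phi'(\iota x)b$. Therefore
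$$\la\phi'(x)(I-B_U)x,w\ra=\big\la\phi'(\iota x)b,\ (I-\F(\Pi))\F(\iota)w\big\ra .$$
By \eqref{eq:phi}, the first vector on the right has squared norm $\sigma^2a^2+\nu'''(1)a^4$. The second has norm $|w|_D$, because $\iota^*\Pi\iota=B_U$. Thus
\begin{equation}\label{eq:second}
\la\phi'(x)(I-B_U)x,w\ra\le\frac\beta2|w|_D^2+\frac{\sigma^2a^2+\nu'''(1)a^4}{2\beta}\,.
\end{equation}
Insert \eqref{eq:first} and \eqref{eq:second} in \eqref{eq:test}, eliminate $|w|_D^2$ by \eqref{eq:a}, and divide by $a^2$. The claim follows from
$$|x-mv-V\phi/\beta|^2=|x-mv-Vw|^2+|w-\phi/\beta|^2.\qedhere$$
\end{proof}

We apply this to \eqref{eq:mf}, with $h=\theta_tM_t$ and $a=\min\{1,(|\dot x_t|+\delta)^{1/3}\}$. Put $\omega_t=(|\dot x_t|+\delta)^{2/3}$. For each $t\le T$ we get $\kappa_t\in[0,1]$ such that, for all $\beta\ge\sigma$,
\begin{equation}\label{eq:key}
\mu_t\le\Lambda(\beta)+\kappa_t(\theta_t-\beta)M_t^2-\frac{\beta\kappa_t}2\Big|x_t-M_tv-\frac{V\phi(x_t)}\beta\Big|^2+K\omega_t .
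\end{equation}
The choices $\beta=\sigma$ and $\beta=\max(\sigma,\theta_t)$, together with \eqref{eq:energy} and H\"older's inequality, give
\begin{equation}\label{eq:mu}
\mu_t\le2\sigma+KM_t^2+K\omega_t,\qquad\mu_t\le\Lambda(\theta_t)+K\omega_t,\qquad\int_0^T\omega_t\,dt\le K\ell^{2/3}.
\end{equation}

\section{Evolution of the Magnetization}\label{sec-mag}

\subsection{Proof Preliminaries}

Let $C(t,u)=\la x_t,x_u\ra$. The vectors $k_t=\bigoplus_q\sqrt{q(q-1)}\,a_qx_t^{\otimes(q-2)}$ satisfy $\la k_t,k_u\ra=\nu''(C(t,u))$. On the full Fock space over their span, with vacuum $\Omega$, let $S_t$ be the sum of the creation and annihilation operators of $k_t$. We use the following standard facts \cite{NS}. The operator $S_t$ has norm $2\sigma$, and its spectral measure at $\Omega$ is the semicircle law on $[-2\sigma,2\sigma]$. Moreover, $\la\Omega,S_{t_1}\cdots S_{t_j}\Omega\ra$ is the sum, over non-crossing pairings of $\{1,\dots,j\}$, of the product of $\la k_{t_i},k_{t_{i'}}\ra$ over the pairs $\{i,i'\}$.

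By the rank-one perturbation formula, the spectral measure of $S_t+\beta\Omega\Omega^*$ at $\Omega$ is
\begin{equation}\label{eq:spec}
\frac{\sqrt{(4\sigma^2-y^2)_+}}{2\pi(\sigma^2+\beta^2-\beta y)}\,dy+{\bf 1}_{|\beta|>\sigma}\Big(1-\frac{\sigma^2}{\beta^2}\Big)\delta_{\beta+\sigma^2/\beta}\,.
\end{equation}
So this operator is at most $\Lambda(\beta)$, and its second min-max value is at most $2\sigma$.

Given a continuous function $\tilde\mu$, let $\Ua_0(t,u)$ and $\Ua(t,u)$ be the propagators generated by $S_t-\tilde\mu_t$ and by $S_t+\theta_t\Omega\Omega^*-\tilde\mu_t$, respectively. Set
$$R(t,u)=\la\Omega,\Ua_0(t,u)\Omega\ra,\qquad\Gamma(t,u)=\la\Omega,\Ua(t,u)\Omega\ra,\qquad\Sigma=\nu''(C)R .$$
Expanding $\Ua_0$ gives the series of \cite{GM} over non-crossing pairings. Splitting each pairing at the partner of the latest time, and then using Duhamel's formula, we find
\begin{align}
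\partial_tR(t,u)&=-\tilde\mu_tR(t,u)+\int_u^t\Sigma(t,r)R(r,u)\,dr,&R(u,u)&=1,\label{eq:R}\\
\Gamma(t,u)&=R(t,u)+\int_u^tR(t,r)\theta_r\Gamma(r,u)\,dr,\label{eq:Duh}\\
\partial_t\Gamma(t,u)&=(\theta_t-\tilde\mu_t)\Gamma(t,u)+\int_u^t\Sigma(t,r)\Gamma(r,u)\,dr,&\Gamma(u,u)&=1.\label{eq:Gamma}
\end{align}
Let $\Ia(t)=\int_0^t|2\sigma-\tilde\mu_r|\,dr$. Since $|\nu''(C)|\le\sigma^2$, the series gives
$|R(t,u)|\le e^{-\int_u^t\tilde\mu}\la\Omega,e^{(t-u)S_0}\Omega\ra$. The Volterra powers of $|R|$ therefore satisfy
\begin{equation}\label{eq:sum}
\sum_{j\ge1}\sigma^{j-1}|R|^{*j}(t,u)\le e^{-\int_u^t\tilde\mu}\big\la\Omega,e^{(t-u)(S_0+\sigma\Omega\Omega^*)}\Omega\big\ra\le e^{\Ia(t)} .
\end{equation}

We choose $\tilde\mu$ so as to absorb the radial part of the error:
\begin{equation}\label{eq:tmu}
\tilde\mu_t=\mu_t-\la\phi'(x_t)x_t,\psi_t\ra,\qquad\psi_t=V^*x_t-\int_0^tR(t,u)\phi(x_u)\,du .
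\end{equation}
The product $R(t,u)e^{\int_u^t\tilde\mu}$ does not depend on $\tilde\mu$. Hence \eqref{eq:tmu} is a linear Volterra integro-differential equation for $\exp\int_0^t\tilde\mu$. It defines $\tilde\mu$ uniquely for as long as $\tilde\mu$ remains bounded.

\begin{lem}\label{lem-err}
For as long as $\tilde\mu$ is defined,
\begin{equation}\label{eq:rep}
x_t=R(t,0)x_0+\int_0^tR(t,u)\big[V\phi(x_u)+\theta_uM_uv\big]du+z_t,
\end{equation}
where $z$ solves the linear equation
\begin{equation}\label{eq:z}
z_t=\int_0^tR(t,u)\big[(I-x_ux_u^*)\phi'(x_u)^*V^*z_u+\varepsilon_u\big]du .
\end{equation}
Moreover, $|z_t|\le2\delta t\,e^{\Ia(t)}$ and $|\mu_t-\tilde\mu_t|\le K|z_t|$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem-err}]
Let $r_t=(I-x_tx_t^*)\phi'(x_t)^*\psi_t$. By \eqref{eq:phi} and \eqref{eq:tmu}, we have $|r_t|\le\sigma|\psi_t|$, and \eqref{eq:mf} becomes
$$\dot x_t=-\tilde\mu_tx_t+\int_0^t\Sigma(t,u)x_u\,du+V\phi(x_t)+\theta_tM_tv+r_t+\varepsilon_t .$$
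Variation of constants with \eqref{eq:R} gives \eqref{eq:rep}, with $z_t=\int_0^tR(t,u)(r_u+\varepsilon_u)du$. Applying $V^*$ to \eqref{eq:rep} shows that $\psi_t=V^*z_t$. This proves \eqref{eq:z} and the bound on $\mu-\tilde\mu$. Finally, iterate the inequality $|z_t|\le\int_0^t|R(t,u)|(\sigma|z_u|+2\delta)du$ and use \eqref{eq:sum}.
\end{proof}

The flow moves slowly most of the time, and this yields lower bounds on the two kernels.

\begin{lem}\label{lem-low}
Suppose $\nu''(C)\ge0$ on $[0,t]^2$. Then for $u\le r\le t$ we have $\Gamma(t,u)\ge\Gamma(t,r)\Gamma(r,u)>0$, and
$$\Gamma(t,u)\ge\exp\Big(\int_u^t(\Lambda(\theta_r)-\tilde\mu_r)\,dr-K(1+t-u)^{4/5}\Big).$$
The same holds for $R$, with $2\sigma$ in place of $\Lambda(\theta_r)$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem-low}]
We treat $\Gamma$; for $R$, replace $\theta_r$ by $0$. We may factor out $\tilde\mu$ and so assume that it vanishes. The series for $R$ has non-negative terms, which increase with the kernel $\nu''(C)$. By \eqref{eq:Gamma}, $\Gamma(t,u)\ge\exp\int_u^t\theta_r\,dr$, and $\Gamma$ increases with both $\nu''(C)$ and $(\theta_r)$. After time $r$, the function $\Gamma(\cdot,u)$ solves the equation of $\Gamma(\cdot,r)$ with an additional non-negative source. This gives the product inequality.

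The second bound is now clear for $t-u\le1$. Otherwise, divide $[u,t]$ into intervals $I_j$ of equal length $L\ge1$, with $L$ of order $(t-u)^{1/4}$. Put $d_j=\int_{I_j}|\dot x|$, so that $\sum_jd_j\le K\sqrt{t-u}$ by \eqref{eq:energy}. On $I_j$ the oscillation of $\theta_r$ is at most $Kd_j$, and $\nu''(C)\ge\sigma_j^2$ on $I_j^2$, where $\sigma_j=(\sigma-Kd_j)_+$. We claim that the value of $\Gamma$ across $I_j$ is at least
\begin{equation}\label{eq:window}
cL^{-3/2}\exp\Big(\int_{I_j}\Lambda(\theta_r)\,dr-KLd_j\Big).
\end{equation}
If $\sigma_j<\sigma/2$, then $d_j\ge c$, and the bound $\Gamma\ge\exp\int\theta_r\,dr$ suffices. Otherwise, compare with the constant kernel $\sigma_j^2$ and the constant $\beta=\min_{I_j}\theta_r$. The resulting lower bound is the integral of $e^{Ly}$ against \eqref{eq:spec}, with $\sigma_j$ in place of $\sigma$. Let $\Lambda_j$ be the top of the support of this measure. Its mass in $[\Lambda_j-1/L,\Lambda_j]$ is at least $cL^{-3/2}$. Indeed, if $\Lambda_j-2\sigma_j\le1/(2L)$, the density alone gives this much, and if not, the atom has mass at least $cL^{-1/2}$. As \eqref{eq:Lambda} is Lipschitz, \eqref{eq:window} follows.

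Multiplying over $j$, the total loss in the exponent is at most
$$KL\sqrt{t-u}+K(t-u)L^{-1}\log(2L)\le K(t-u)^{4/5}.\qedhere$$
\end{proof}

\subsection{Control up to Logarithmic Times}

Let $\tau=\inf\{t:|M_t|\ge1/\ell\}$ and $T_*=\min\{T,\tau+\ell^{9/10}\}$. In what follows, $\Ea$ stands for $\exp(K\ell^{4/5})$ if all times in the formula are at most $\tau$, and for $\exp(K\ell^{9/10})$ otherwise. In both cases $\Ea=N^{o(1)}$.

\begin{prop}\label{prop-M}
The function $\tilde\mu$ is defined on $[0,T_*]$, and $|z_t|\le\Ea N^{-1/2}$ there. For $0\le u\le t\le T_*$,
\begin{align}
M_t&=\frac{\Gamma(t,0)}{\Gamma(u,0)}\Big(M_u+O(\Ea N^{-1/2})\Big),\label{eq:M}\\
\frac{\Gamma(t,0)}{\Gamma(u,0)}&\ge\exp\Big(\int_u^t(\Lambda(\theta_r)-\mu_r)\,dr-K\ell^{4/5}\Big).\label{eq:ratio}
\end{align}
For $t\le\min\{\tau,T\}$ we also have
\begin{equation}\label{eq:size}
\Ea^{-1}e^{\lambda t}\le\Gamma(t,0)\le\Ea e^{\lambda t}.
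\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop-M}]
Let $T'\le T_*$ be the largest time up to which $|z_t|\le N^{-1/4}$ and $C\ge-N^{-1/4}$. On $[0,T']$ we have $|\tilde\mu-\mu|\le KN^{-1/4}$. Since $\nu''(0)>0$, Lemma \ref{lem-low} applies there, and \eqref{eq:ratio} follows. We prove the other estimates on $[0,T']$, and then show that $T'=T_*$.

\smallskip\noindent$\bullet$ {\it The bound on $z$.}
The range of $V$ is orthogonal to $U_2$. Taking the inner product of \eqref{eq:rep} with $e_2$ thus gives $R(t,0)\le2$. By Lemma \ref{lem-low}, this forces $\int_0^t(2\sigma-\tilde\mu)\le K\ell^{4/5}$. On the other hand, by \eqref{eq:mu},
$$\int_0^t(\tilde\mu_r-2\sigma)_+\,dr\le K\ell^{2/3}+K\int_0^tM_r^2\,dr .$$
The last integral is $o(1)$ for $t\le\tau$, and at most $2\ell^{9/10}$ for $t\le T_*$. Hence $e^{\Ia(t)}\le\Ea$, and Lemma \ref{lem-err} gives $|z_t|\le\Ea N^{-1/2}$.

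\smallskip\noindent$\bullet$ {\it The equation for $M$.}
Taking the inner product of \eqref{eq:rep} with $v$,
\begin{equation}\label{eq:Meq}
M_t=\zeta_t+\int_0^tR(t,u)\theta_uM_u\,du,\qquad\zeta_t=R(t,0)M_0+\la v,z_t\ra=O(\Ea N^{-1/2}).
\end{equation}
By \eqref{eq:Duh}, its solution is $M_t=\zeta_t+\la\Omega,Y_t\ra$, where $Y_t=\int_0^t\theta_u\zeta_u\,\Ua(t,u)\Omega\,du$.

Let $y_t=\Ua(t,0)\Omega$ and $G(t)=\exp\int_0^t(\Lambda(\theta_r)-2\sigma)dr$, a non-decreasing function. The generator of $\Ua$ is at most $\Lambda(\theta_t)-\tilde\mu_t$. That of its second exterior power is at most $\Lambda(\theta_t)+2\sigma-2\tilde\mu_t$. Together with Lemma \ref{lem-low} and $e^{\Ia(t)}\le\Ea$, this gives
\begin{equation}\label{eq:wedge}
\|\Ua(t,u)\|+\|{\textstyle\bigwedge^2}\,\Ua(t,u)\|\le\Ea\,\frac{G(t)}{G(u)},\qquad\frac{G(t)}\Ea\le\Gamma(t,0)\le|y_t|\le\Ea G(t).
\end{equation}
Before time $\tau$ we have $|\theta_r-\theta|\le K/\ell$, so $G(t)$ is within a constant factor of $e^{\lambda t}$. This proves \eqref{eq:size}.

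Next,
$$Y_u\wedge y_u=\int_0^u\theta_r\zeta_r\,{\textstyle\bigwedge^2}\,\Ua(u,r)\,(\Omega\wedge y_r)\,dr$$
has norm at most $\Ea N^{-1/2}G(u)$, by \eqref{eq:wedge}. Dividing by $|y_u|$, we find a scalar $c_u$ with $|Y_u-c_uy_u|\le\Ea N^{-1/2}$. Propagating from $u$ to $t\ge u$ gives
$$|M_t-c_u\Gamma(t,0)|\le\Ea N^{-1/2}\,\frac{G(t)}{G(u)}\le\Ea N^{-1/2}\,\frac{\Gamma(t,0)}{\Gamma(u,0)}\,.$$
Use this at times $t$ and $u$, and eliminate $c_u$. The result is \eqref{eq:M}.

\smallskip\noindent$\bullet$ {\it The bound on $C$.}
By \eqref{eq:M}, if $u<t$ and $M_uM_t<0$, then $|M_u|\le\Ea N^{-1/2}$. So $M_uM_t\ge-\Ea N^{-1/2}$ in all cases. By \eqref{eq:rep}, up to an error $O(|z_t|)$, the vector $x_t$ is the orthogonal sum of $M_tv$, a positive multiple of $e_2$, and $V\int_0^tR(t,r)\phi(x_r)dr$. Therefore
$$C(t,u)\ge\int_0^t\!\!\int_0^uR(t,r)R(u,r')\,\nu'(C(r,r'))\,dr'dr-\Ea N^{-1/2}.$$
Here $R\ge0$ and $\nu'(C)\ge-\sigma^2C_-$. Iterating the resulting inequality for $C_-$ and using \eqref{eq:sum},
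$$C_-(t,u)\le\Ea N^{-1/2}\sum_{j\ge0}\sigma^{2j}(R^{*j}1)(t)\,(R^{*j}1)(u)\le\Ea N^{-1/2}\big(1+\sigma Te^{\Ia(T')}\big)^2 .$$

Both $|z|$ and $C_-$ are thus at most $N^{-1/2+o(1)}$ up to time $T'$. By continuity, $T'=T_*$.
\end{proof}

\section{The Recovery Regime}\label{sec-rec}

\subsection{Leaving the Equator}

The error in \eqref{eq:M} is larger than $M_0$. We must therefore rule out a cancellation between the initial condition and the cavity field. For this we compare two replicas with different initial magnetizations. Set $t_1=\ell^{9/10}$.

\begin{lem}\label{lem-seed}
If $\theta>\sigma$, then with high probability $|M_{t_1}|\ge N^{-1/2}e^{\lambda t_1/2}$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem-seed}]
Let $M_0'$ be an independent copy of $M_0$. Let $x'$ be the flow with the same disorder, the same $e_2$, and initial magnetization $M_0'$; primes will refer to it. Given the disorder and $e_2$, the two flows are independent and identically distributed. By Jensen's inequality, it suffices to show that with high probability at least one of them satisfies the claim. We include both in one exploration, and may assume that
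$$|M_0|,|M_0'|\le\ell N^{-1/2},\qquad|M_0'-M_0|\ge\ell^{-1}N^{-1/2}.$$

By \eqref{eq:M} with $u=0$ and \eqref{eq:size}, both $\tau$ and $\tau'$ exceed $t_1$. On $[0,t_1]$, every Gronwall factor $e^{Kt}$ is $N^{o(1)}$. Write $O_j$ for a quantity bounded there by $N^{-j/2+o(1)}$.

Each of $M,M',z,z',\varepsilon,\varepsilon'$ is $O_1$, and so is $x'-x$. It follows that $C'-C$, $\theta'_t-\theta_t$ and $\tilde\mu'-\tilde\mu$ are $O_1$. By the series for the response, $R'-R=O_1$ as well. Since ${\mathsf e}$ is $K\delta$-Lipschitz, $\varepsilon'-\varepsilon=O_2$.

Subtract the two versions of \eqref{eq:z}. Their kernels are bounded by $Ke^{K(t-u)}$, so Gronwall's lemma gives $z'-z=O_2$. Subtracting the two versions of \eqref{eq:Meq}, we get
$$M'_t-M_t=R(t,0)(M_0'-M_0)+\int_0^tR(t,u)\theta_u(M'_u-M_u)\,du+O_2 .$$
By \eqref{eq:Duh}, this means that $M'_t-M_t=\Gamma(t,0)(M_0'-M_0)+O_2$. Hence, by \eqref{eq:size},
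$$|M'_{t_1}-M_{t_1}|\ge\ell^{-1}N^{-1/2}e^{\lambda t_1-K\ell^{4/5}}-N^{-1+o(1)}>3N^{-1/2}e^{\lambda t_1/2},$$
which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-threshold}]
By \eqref{eq:M} with $u=0$ and \eqref{eq:size},
\begin{equation}\label{eq:upper}
|M_t|\le N^{-1/2+o(1)}e^{\lambda t},\qquad t\le\min\{\tau,T\}.
\end{equation}
If $\theta\le\sigma$, then $\lambda=0$, so $\tau>T$, and (a) follows.

Now let $\theta>\sigma$, and take $A>1/\lambda$. By Lemma \ref{lem-seed}, the term $M_{t_1}$ dominates the error in \eqref{eq:M} for $u=t_1$ and $t\le\tau$. Thus, on $[t_1,\min\{\tau,T\}]$, the magnetization has constant sign and $|M_t|=N^{-1/2+o(1)}e^{\lambda t}$. Consequently
$$\tau=(1+o(1))\frac\ell{2\lambda},\qquad T_*=\tau+\ell^{9/10}.$$

Apply \eqref{eq:M} again, with $u=\tau$ and $|M_\tau|=1/\ell$. It shows that $M$ keeps its sign up to time $T_*$, and that $\Gamma(T_*,0)/\Gamma(\tau,0)\le2\ell$. Let $K_1$ be the constant in the second inequality of \eqref{eq:mu}. By \eqref{eq:ratio} and \eqref{eq:mu},
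$$\int_\tau^{T_*}\big(\Lambda(\theta_t)-\mu_t+2K_1\omega_t\big)dt\le K\ell^{4/5},$$
and the integrand is at least $K_1\omega_t$. The interval has length $\ell^{9/10}$. So there is a time $t_*\in[\tau,T_*]$ at which
\begin{equation}\label{eq:tstar}
|\dot x_{t_*}|=o(1),\qquad\mu_{t_*}=\Lambda(\theta_{t_*})+o(1).
\end{equation}
Write $m=M_{t_*}$. If $\vartheta(m)\ge\sigma+c$ for a constant $c>0$, then \eqref{eq:key} with $\beta=\sigma$ gives
\begin{equation}\label{eq:kappa}
\kappa_{t_*}m^2\ge1-\frac\sigma{\vartheta(m)}-o(1).
\end{equation}
Choose $\epsilon_0>0$ such that $\vartheta(r)>\sigma$ and $r^2<1-\sigma/\vartheta(r)$ for all $|r|\le2\epsilon_0$. Since $\kappa_{t_*}\le1$, we must have $|m|>2\epsilon_0$. Hence $\tau\le\tau_\epsilon\le T_*$ for every fixed $\epsilon\in(0,\epsilon_0]$, which proves (b).
\end{proof}

\subsection{Identifying the Limit}

We now specialize to \eqref{eq:mt}. With $\gamma=1/\Delta_p$, we have
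$$\vartheta(m)=\theta+\gamma m^{p-2},\qquad\nu'(1)=\theta+\gamma,\qquad\sigma^2=\theta+(p-1)\gamma .$$

\begin{lem}\label{lem-root}
If $\theta>\sigma$, then \eqref{eq:mstar} has a unique root $m_*$ in $[0,1]$. It lies in $(0,1)$ and satisfies $(1-m_*^2)f''(m_*)<\vartheta(m_*)$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem-root}]
The left side of \eqref{eq:mstar} equals $\theta^2>\nu'(1)$ at $0$ and vanishes at $1$. So roots exist, and all lie in $(0,1)$. At any root $m$,
$$(p-2)\gamma=\sigma^2-\nu'(1)<\vartheta(m)^2-\nu'(1)=m^2\vartheta(m)^2,$$
and therefore
$$(1-m^2)\vartheta'(m)=\frac{\nu'(1)(p-2)\gamma m^{p-3}}{\vartheta(m)^2}<\nu'(1)m^{p-1}\le m\vartheta(m).$$
This says that the left side of \eqref{eq:mstar} has negative derivative at every root, so the root is unique. Since $f''=\vartheta+m\vartheta'$, it also gives the stated inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-limit}]
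We continue with the time $t_*$ of \eqref{eq:tstar}. Suppose that $p$ is even, or that $M_{t_1}>0$. Then $m=M_{t_*}$ satisfies $\vartheta(m)\ge\theta>\sigma$, so $\kappa_{t_*}\ge c$ by \eqref{eq:kappa}. Now \eqref{eq:key}, with $\beta=\vartheta(m)$, shows that $x=x_{t_*}$ satisfies
\begin{equation}\label{eq:rs}
x=mv+\frac{V\phi(x)}{\vartheta(m)}+o(1).
\end{equation}
Taking norms gives $1-m^2=\nu'(1)/\vartheta(m)^2+o(1)$. Hence $|m|=m_*+o(1)$, by Lemma \ref{lem-root}.

We next bound the Hessian. Let $\bar x$ and $y$ be given by Lemma \ref{lem-explore}(ii) at time $t_*$. The relation \eqref{eq:rs} also holds for $\bar x$. Differentiating \eqref{eq:grad}, and writing $b=\la y,v\ra$, we find
\begin{align*}
\Hess\Ha(\bar x)[y,y]={}&2\la V^*y,\phi'(\bar x)y\ra+\la V^*\bar x,\phi''(\bar x)[y,y]\ra\\
&+f''(m)b^2-\Lambda(\vartheta(m))+o(1).
\end{align*}
The second term is $o(1)$. Indeed, $V^*\bar x=\phi(\bar x)/\vartheta(m)+o(1)$, while $\la\phi(\bar x),\phi''(\bar x)[y,y]\ra=\nu'''(1)\la\bar x,y\ra^2=0$.

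In the first term, $\phi'(\bar x)y$ has norm $\sigma$ and is orthogonal to $\phi(\bar x)$. We have $|V^*y|^2\le1-b^2$, and $\la V^*y,\phi(\bar x)\ra=-\vartheta(m)mb+o(1)$ by \eqref{eq:rs}. So the component of $V^*y$ orthogonal to $\phi(\bar x)$ has squared norm at most
$$1-b^2-\frac{\vartheta(m)^2m^2b^2}{\nu'(1)}+o(1)=1-\frac{b^2}{1-m^2}+o(1).$$
Using \eqref{eq:Lambda} with $r=b^2/(1-m^2)$, we conclude that
$$\Hess\Ha(\bar x)[y,y]\le\Lambda\big((1-m_*^2)f''(m_*)\big)-\Lambda(\vartheta(m_*))+o(1)\le-c .$$
The last step uses Lemma \ref{lem-root} and $\vartheta(m_*)>\sigma$.

By the choice of $y$, the largest eigenvalue of $\Hess\Ha(\bar x)$ is at most $-c$. As the third derivatives are bounded, the same holds, with a smaller $c$, on a ball of constant radius around $x_{t_*}$. We now return to the exact flow \eqref{eq:flow}, for which $\frac d{dt}|\dot x_t|^2=2\Hess\Ha(x_t)[\dot x_t,\dot x_t]$. Inside the ball its speed decays exponentially, starting from $o(1)$. So the flow travels a total distance $o(1)$ after time $t_*$, and converges to a non-degenerate local maximum. Since $t_*=(1+o(1))\ell/(2\lambda)$, this proves the stated conclusion.

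It remains to show that $\P(M_{t_1}>0)\to1/2$. Let $\hat x$ be the flow with the same $H$ and $x_0$, but with signal $-v$. At a point of magnetization $r$, the two vector fields differ by $O(r^2)$. By \eqref{eq:upper} and Gronwall's lemma, $|\hat x_{t_1}-x_{t_1}|\le N^{-1+o(1)}$. In view of Lemma \ref{lem-seed}, the variables $M_{t_1}$ and $\la\hat x_{t_1},-v\ra$ therefore have opposite signs with high probability. By rotation invariance they have the same law, and the proof is complete.
\end{proof}

\end{document}
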